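\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,bm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ba}{{\bm\alpha}}
\newcommand{\bb}{{\bm\beta}}
\newcommand{\bg}{{\bm\gamma}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bdry}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
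\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title[Strong cobordism maps in ECH]{Strong symplectic cobordisms and integral embedded contact homology via holomorphic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every strong symplectic cobordism between non-degenerate contact $3$-manifolds, we construct chain maps on embedded contact homology (ECH) with integer coefficients by counting curves. The curves are holomorphic outside finitely many small bidiscs, in which their Weierstrass polynomials have a prescribed simple pole. This condition removes the multiple covers of negative ECH index. We prove that the maps are independent of all choices up to chain homotopy, satisfy the composition law, and extend Taubes' Gromov invariant of index $0$ classes in closed minimal symplectic $4$-manifolds. Seiberg-Witten theory is not used.
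\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

In this paper, we construct the cobordism maps of ECH by counting curves, over $\Z$, with no exactness hypothesis and no restriction on the types of Reeb orbits. Given a strong symplectic cobordism $(X,\omega)$ from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$, a class $A\in H_2(X,\bdry X)$, and $L\in\R$, we obtain a chain map
\begin{equation*}
\Phi_{X,A}\colon ECC^{L}(Y_+,\lambda_+,\bdry_+A,J_+)\to ECC^{L+\rho(A)}(Y_-,\lambda_-,\bdry_-A,J_-),
\end{equation*}
where the shift $\rho(A)$ vanishes for exact cobordisms. We show in Theorem \ref{thm:main} that its chain homotopy class is an invariant and is functorial.

Hutchings-Taubes \cite{HT3} defined maps for exact cobordisms using Seiberg-Witten theory. Hutchings extended that definition to strong cobordisms in unpublished work (see the summary in \cite{C3}), and the form of our theorem is modeled on his. A direct count is obstructed by multiple covers of negative ECH index \cite[Section 5.5]{H3}; see \cite{Be,MST} for recent statements of the problem. Gerig \cite{G} and, for periodic Floer homology, Chen \cite{C2} gave direct counts for special cobordisms in which such covers can be avoided.

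The closest earlier result is due to Rooney \cite{R}. For an exact cobordism between $L$-supersimple contact manifolds, which have no elliptic orbits of action less than $L$, he defines a chain map over $\Z/2\Z$ by adding a count of buildings to the count of index $0$ curves. (The preprint \cite{C1} works in the same setting, but its Lemma 3.3 omits the disconnected covers of planes that Rooney treats.) We remove the hypotheses on the cobordism, the orbits, and the coefficients. We also prove independence of the almost complex structure and the composition law, which are not addressed in \cite{R}.

Section \ref{sec:background} contains background. Sections \ref{sec:grafted}, \ref{sec:index}, and \ref{sec:gluing} develop the curves that we count, and Section \ref{sec:map} proves the main theorem. The rest of this section describes the ingredients in order and ends with the definition of $\Phi_{X,A}$.

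\subsection{Strong cobordisms and filtered ECH}

A \textbf{strong symplectic cobordism} from $(Y_+,\lambda_+)$ to $(Y_-,\lambda_-)$ is a compact symplectic $4$-manifold $(X,\omega)$ with $\bdry X=Y_+-Y_-$ and $\omega|_{Y_\pm}=d\lambda_\pm$. The manifolds $Y_\pm$ may be empty or disconnected. For $A\in H_2(X,\bdry X)$, write $\bdry A=\bdry_+A-\bdry_-A$, choose a representing chain, and set
\begin{equation*}
\rho(A)=\int_A\omega-\int_{\bdry_+A}\lambda_++\int_{\bdry_-A}\lambda_-.
\end{equation*}
This number depends only on $A$. An almost complex structure $J$ on the completion $\wh X$ is \textbf{admissible} if it is tamed by $\omega$ on $X$ and agrees, on the ends and near $\bdry X$, with the generic structures $J_\pm$ used to define ECH.

Until Section \ref{subsec:nonflat}, we assume that the pairs $(\lambda_\pm,J_\pm)$ are \emph{flat}, meaning that they have a standard integrable form near the elliptic orbits of bounded action. By a result of Taubes, this can be arranged without changing the filtered chain complexes; see Section \ref{subsec:flat}.

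\subsection{Grafted currents}

Write $D_r=\{z\in\C : |z|<r\}$. In $\C^2$, with coordinates $(z,w)$ and standard form $\omega_0$, set
\begin{equation*}
K=\ol D_1\times\ol D_{3/2},\quad U=D_2\times D_2,\quad H=\ol D_2\times\bdry D_2,\quad G=H\cup\big(\bdry D_2\times\{1\le|w|\le2\}\big).
\end{equation*}
Fix a smooth function $\phi\colon\C^2\to[0,1]$ that equals $1$ within distance $\frac18$ of $G$ and is supported within distance $\frac14$ of $G$. Fix a smooth function $f\colon\R\to[0,1]$ that equals $1$ near $0$ and vanishes on $[\frac1{64},\infty)$.

\begin{defn}
\label{defn:box}
Let $J'$ be an almost complex structure on $\wh X$. A \textbf{box} of degree $d\ge1$ is a $J'$-holomorphic embedding of $\ol D_3\times\ol D_3$ into $\wh X$, labeled by $d$. Let $\cC$ be a $J'$-holomorphic current in the complement of $K$. We say that $\cC$ \textbf{fits} the box if it misses $G$ and has intersection number $d$ with the discs $\{z\}\times D_2$ for $1<|z|<2$. In that case set $\psi(\cC)=f(\int_\cC\phi\,\omega_0)$. Otherwise set $\psi(\cC)=0$.
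\end{defn}

\begin{defn}
\label{defn:grafted}
Fix finitely many disjoint boxes of degrees $d_i$, and complex numbers $\eps_i$ with $|\eps_i|<8^{-d_i}$. A \textbf{grafted current} from $\ba$ to $\bb$ is a $J'$-holomorphic current $\cC$ in $\wh X\setminus\bigcup K_i$, asymptotic to the orbit sets $\ba$ and $\bb$, that satisfies the following for each $i$, where $\nu_i=\eps_i\psi_i(\cC)$.
\begin{enumerate}
\item If $\nu_i=0$, then $\cC$ extends holomorphically over $K_i$.
\item If $\nu_i\ne0$, then $\cC\cap U_i$ is the divisor of $Q_i+\nu_i/z$ in $\{1<|z|<2\}\times\C$, where $Q_i=w^{d_i}+a_1(z)w^{d_i-1}+\cdots+a_{d_i}(z)$ has coefficients holomorphic on all of $D_2$.
\end{enumerate}
The box is \textbf{inactive} in the first case and \textbf{active} in the second.
\end{defn}

The sets $K_i$ are contractible, so a grafted current has a relative homology class and hence an ECH index $I$. The pole joins all sheets of $\cC$ in an active box into one component of multiplicity one. Describing sheets by their symmetric functions is an idea that we take from Taubes \cite{T2}, Donaldson-Smith \cite{DS}, and Usher \cite{U}; the last two references perturb in the fiberwise symmetric product of a Lefschetz fibration. Our perturbation is local and needs no fibration.

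\subsection{The index inequality}

Let $B$ be a point or $[0,1]$, let $k=\dim B$, and let $\{J_b\}_{b\in B}$ be admissible. Given $L$ and $A$, we define in Section \ref{sec:index} a class of \emph{perturbations} $\bp$ over $B$. For each $b$, a perturbation provides a structure $J_b'$ that is $C^0$-close to $J_b$, a set of boxes, and numbers $\eps_i$.

\begin{thm}
\label{thm:index}
Let $\bp$ be a small generic perturbation over $B$, and let $\cC$ be a grafted current from $\ba$ to $\bb$ in class $A$, where the action $\cA(\ba)$ is less than $L$. Then $I(\cC)\ge-k$. Suppose that $I(\cC)=-k$, or that $I(\cC)=1-k$ and $\ba,\bb$ are ECH generators. Then $\cC$ is embedded, is cut out transversely with Fredholm index $I(\cC)$, and satisfies the ECH partition conditions.
\end{thm}

Throughout, ``embedded'' includes having multiplicity one. We write $\cM^j(\ba,\bb)$ for the set of pairs $(b,\cC)$ with $\cC$ as above and $I(\cC)=j$.

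\subsection{The gluing problem}

At an elliptic orbit, the ends of two curves that are to be glued usually have different multiplicities. In symplectizations, Hutchings-Taubes \cite{HT1,HT2} handle this with obstruction bundles. Near a flat orbit, the symmetric functions of the sheets satisfy a linear equation, and no obstruction appears.

\begin{thm}
\label{thm:gluing}
In the setting of Theorem \ref{thm:index}, let $\ba$ and $\bb$ be ECH generators. Then $\cM^{-k}(\ba,\bb)$ is a finite signed set, and $\cM^{1-k}(\ba,\bb)$ is an oriented $1$-manifold whose boundary lies over $\bdry B$. It is compact apart from finitely many ends. Each end converges to a broken current with two levels: a grafted current with $I=-k$, and a current with $I=1$ in $\R\times Y_+$ or $\R\times Y_-$.

Fix such a broken current, with intermediate orbit set $\bg$. If $\bg$ is not an ECH generator, the ends converging to it cancel in pairs. If $\bg$ is a generator, exactly one end converges to it. The sign of this end is the product of the signs of the levels when $k=0$ and the symplectization level is on top, and is the negative of that product otherwise.
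\end{thm}

\subsection{Definition of the chain map}

\begin{defn}
\label{defn:map}
Choose close flat approximations of $(\lambda_\pm,J_\pm)$, an admissible $J$, and a small generic perturbation of $J$. For an ECH generator $\ba$ in class $\bdry_+A$ with $\cA(\ba)<L$, set
\begin{equation*}
\Phi_{X,A}(\ba)=\sum_{\bb}\#\cM^0(\ba,\bb)\cdot\bb,
\end{equation*}
where $\bb$ runs over ECH generators and $\#$ is the signed count.
\end{defn}

Our main result, proved in Section \ref{sec:map}, is the following.

\begin{thm}
\label{thm:main}
Let $(X,\omega)$ be any strong symplectic cobordism between closed $3$-manifolds with non-degenerate contact forms $\lambda_\pm$, and let $J_\pm$ be generic. For all $A$ and $L$, the map $\Phi_{X,A}$ is a chain map over $\Z$ from $ECC^L(Y_+,\lambda_+,\bdry_+A,J_+)$ to $ECC^{L+\rho(A)}(Y_-,\lambda_-,\bdry_-A,J_-)$. It has the following properties.
\begin{enumerate}
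\item \textup{(Invariance)} Its chain homotopy class is independent of the choices in Definition \ref{defn:map} and is compatible with increasing $L$. The class is unchanged by a deformation $\omega_b$ of $\omega$ that is constant near $\bdry X$, if the target is filtered at $L+\max_b\rho_b(A)$.
\item \textup{(Composition)} Let $X$ be the union of strong cobordisms $X_1$ from $(Y_+,\lambda_+)$ to $(Y,\lambda)$ and $X_2$ from $(Y,\lambda)$ to $(Y_-,\lambda_-)$, with $\lambda$ non-degenerate. For $A_j\in H_2(X_j,\bdry X_j)$, there is a chain homotopy
\begin{equation*}
\Phi_{X_2,A_2}\circ\Phi_{X_1,A_1}\simeq\sum_{A|_{X_1}=A_1,\ A|_{X_2}=A_2}\Phi_{X,A},
\end{equation*}
where all but finitely many terms can be taken to be zero.
\item \textup{(Trivial cobordisms)} For $([-a,0]\times Y,d(e^s\lambda))$, with the same complex structure on $\ker\lambda$ at both ends, $\Phi_{X,A}$ can be taken to send each generator to itself.
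\item \textup{(Holomorphic curves)} For any admissible $J$, the choices can be made so that $\langle\Phi_{X,A}\ba,\bb\rangle=0$ unless there is a broken $J$-holomorphic current from $\ba$ to $\bb$ in class $A$ with $I=0$. If the ends are flat and all such currents are unbroken, embedded, and regular of Fredholm index $0$, then the coefficient is their signed count.
\item \textup{(Closed manifolds)} Suppose that $\bdry X=\varnothing$, that $I(A)=0$, and that $A\cdot E\ge-1$ for every embedded symplectic sphere $E$ of square $-1$. Then, for large $L$, $\Phi_{X,A}\colon\Z\to\Z$ is multiplication by Taubes' Gromov invariant $Gr(X,A)$.
\end{enumerate}
\end{thm}

By (1), the maps pass to unfiltered ECH in the direct limit. Parts (2) and (5) give a gluing formula for the Gromov invariant.

\begin{cor}
Let a closed minimal symplectic $4$-manifold $X$ be divided by a contact type hypersurface, with non-degenerate contact form, into a concave part $X_1$ and a convex part $X_2$. Then $\Phi_{X_2,A_2}(\Phi_{X_1,A_1}(1))$ is the sum of $Gr(X,A)$ over the classes $A$ with $I(A)=0$ that restrict to $A_1$ and $A_2$.
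\end{cor}

We expect $\Phi_{X,A}$ to induce the map defined by Seiberg-Witten theory, but we do not prove this. Nor do we compare it with the map of \cite{R}.

\section{Background}
\label{sec:background}

In this section, we fix notation and state the results that we use.

\subsection{The ECH chain complex}

We follow \cite{H3}. An \textbf{orbit set} is a finite set of embedded Reeb orbits with positive multiplicities. It is an \textbf{ECH generator} if its hyperbolic orbits have multiplicity $1$. The group $ECC^L(Y,\lambda,\Gamma,J)$ is generated over $\Z$ by the ECH generators in class $\Gamma$ with action less than $L$. The positive hyperbolic orbits in a generator are ordered, and reordering them multiplies it by the sign of the permutation. The differential is the signed count of holomorphic currents in $\R\times Y$ with $I=1$, modulo translation. Signs come from the coherent orientations of \cite{BM} and \cite[Section 9]{HT2}.

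Let $\tau$ trivialize the contact structure over the Reeb orbits. For a current $\cC$ and a simple, possibly disconnected, curve $C$, we have
\begin{equation}
\label{eqn:indices}
I(\cC)=c_\tau(\cC)+Q_\tau(\cC)+\mu^I_\tau(\ba,\bb),\qquad
\ind(C)=-\chi(C)+2c_\tau(C)+\mu_\tau(C).
\end{equation}
Here $\mu_\tau(C)$ is the sum of the Conley-Zehnder indices of the positive ends minus that of the negative ends. The index $I$ depends only on $\ba$, $\bb$, and the relative homology class, and it is additive over the levels of a broken current.

\begin{fact}
\label{fact:ech}\hfill
\begin{enumerate}
\item \cite[Theorem 4.15]{H2} A simple curve satisfies $\ind(C)\le I(C)$. If equality holds, then $C$ is embedded and satisfies the partition conditions. In particular, its ends at a positive hyperbolic orbit have multiplicities $(1,\ldots,1)$, and its ends at a negative hyperbolic orbit have multiplicities $(2,\ldots,2)$ or $(2,\ldots,2,1)$.
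\item \cite[Theorem 5.1]{H2} If $C$ and $C'$ have no common component, then $I(C+C')\ge I(C)+I(C')$.
\item \cite[Proposition 3.7 and Lemma 5.10]{H3} For generic $J$, a current in $\R\times Y$ has $I\ge0$, with equality only for unions of trivial cylinders with multiplicities. A current with $I=1$ is the disjoint union of such cylinders and an embedded regular curve with $\ind=I=1$. Between given orbit sets there are finitely many of these, up to translation.
\item \cite[proof of Lemma 1.7]{HT1} For a connected surface in a tubular neighborhood of $\R\times\gamma$, with positive and negative ends at covers of $\gamma$, the number $\ind$ in \eqref{eqn:indices} is non-negative. If $\gamma$ is hyperbolic, it vanishes only for cylinders.
\end{enumerate}
\end{fact}

Parts (1) and (2) follow from the relative adjunction formula, positivity of intersections, and asymptotic estimates. They therefore hold in any almost complex $4$-manifold that has the form of a symplectization along the ends of the curves.

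The adjunction formula also shows that $I(C)\equiv\ind(C)\pmod 2$ when $\ba$ and $\bb$ are generators. Indeed, if $C$ has $n$ ends of total multiplicity $m$ at an elliptic orbit, then their writhe and their contribution to $\mu^I_\tau-\mu_\tau$ both have the parity of $m-n$. In particular, $I(C)$ is even if all ends of $C$ are elliptic.

\subsection{Flat pairs}
\label{subsec:flat}

Fix an action bound $L_*$ larger than all filtration levels under discussion.

\begin{defn}
\label{defn:flat}
The pair $(\lambda,J)$ is \textbf{flat} if, for each embedded elliptic orbit $\gamma$ of action less than $L_*$ and rotation number $\theta$, a neighborhood of $\R\times\gamma$ has coordinates $(\sigma,t,w)\in\R\times(\R/2\pi\Z)\times D_r$ such that $\R\times\gamma=\{w=0\}$, translations shift $\sigma$ alone, and the functions $\sigma+it$ and $e^{\theta\sigma}w$ are $J$-holomorphic.
\end{defn}

A pair with no elliptic orbits of action less than $L_*$ is automatically flat.

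\begin{fact}[{\cite[Proposition 2.5 and Appendix]{T3}; see also \cite[Lemma 3.6 and Section 6.3]{HT3}}]
\label{fact:flat}
Let $\lambda$ be non-degenerate, let $J$ be generic, and let $L_*$ not be the action of an orbit set. There is a path of pairs from $(\lambda,J)$ to a generic flat pair, arbitrarily $C^1$-small in $\lambda$ and $C^0$-small in $J$, along which the orbits of action less than $L_*$ stay non-degenerate and keep their images and actions. The resulting identification of generators is an isomorphism of the integral complexes $ECC^{L_*}$.
\end{fact}

We call the endpoint, together with the path, a \textbf{flat approximation}. Taubes' normal form at an elliptic orbit of action $\ell$ is
\begin{equation*}
\lambda=\tfrac{\ell}{2\pi}\left((1-\theta|w|^2)\,dt+\tfrac i2(w\,d\bar w-\bar w\,dw)\right),
\end{equation*}
with $(1,0)$-forms spanned by $ds+i\lambda$ and $dw-i\theta w\,dt$. It satisfies Definition \ref{defn:flat} with $\sigma=2\pi s/\ell-|w|^2/2$, because $d(\sigma+it)=\frac{2\pi}{\ell}(ds+i\lambda)-\bar w(dw-i\theta w\,dt)$.

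\subsection{Compactness}

Set $X'=X\cup([0,1]\times Y_+)$. All perturbations will be supported in $X'$.

\begin{lemma}
\label{lemma:compact}
Let $J$ be admissible, and let $J_n\to J$ uniformly, with $J_n=J$ outside $X'$. Let $\cC_n$ be locally integral cycles from $\ba$ to $\bb_n$ in classes with the same value of $\rho$. Suppose that $\cC_n$ is the sum of a $J_n$-holomorphic chain with positive multiplicities and a chain in $X'$ whose mass tends to $0$. Then a subsequence converges to a broken $J$-holomorphic current, and for large $n$ has the same orbit sets and relative homology class as the limit. In particular, $\cA(\bb_n)\le\cA(\ba)+\rho$ for these $n$. The supports converge locally in the Hausdorff sense on any open set in which all $\cC_n$ are holomorphic.
\end{lemma}

\begin{proof}
For $a>0$, let $\omega^a$ equal $\omega$ on $X$ and $d(e^{as}\lambda_+)$ on $[0,1]\times Y_+$. It tames $J_n$ uniformly for large $n$. Stokes' theorem gives
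\begin{equation}
\label{eqn:energy}
e^a\!\int_{\cC_n\cap([1,\infty)\times Y_+)}\!\!d\lambda_++\int_{\cC_n\cap X'}\omega^a+\int_{\cC_n\cap((-\infty,0]\times Y_-)}\!\!d\lambda_-=e^a\cA(\ba)-\cA(\bb_n)+\rho.
\end{equation}
This bounds the mass in $X'$, the energy on the ends, and the mass in each piece of an end of unit length. Taking $a$ small, it also bounds the action of the slices in the negative end by $\cA(\ba)+\rho+o(1)$.

By the Federer-Fleming theorem, $\cC_n$ and any sequence of its translates in an end have subsequences converging in the local flat topology. Each limit is an integral cycle with positively oriented complex tangent planes. Such a cycle is a holomorphic current \cite{RT}; the local compatible symplectic form required there always exists in dimension $4$ \cite{Le}. Monotonicity gives convergence of supports. The extraction of levels and the statement about homology use only this local compactness, the energy bound, and non-degeneracy, and they proceed as in \cite[Lemma 5.11]{H3}.
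\end{proof}

The proof applies equally to compact families of $J$ and to stretching a neck. It also applies when the ends of $J_n$ are flat approximations converging to the ends of $J$, and $\omega$ is replaced by cobordism forms for these ends that converge uniformly to $\omega$.

\section{Grafted Currents}
\label{sec:grafted}

In this section, we show that grafted currents are closed under limits, and that they are ordinary holomorphic curves in an auxiliary manifold.

\subsection{Limits}

A holomorphic curve through a point of $G$ has $\int\phi\,\omega_0\ge\pi/64$. Hence $\psi$ vanishes near any current that meets $G$. Among currents that miss $G$, the intersection number in Definition \ref{defn:box} is locally constant. It follows that $\psi$ is continuous, and that it vanishes near any current that does not fit the box.

\begin{lemma}
\label{lemma:roots}
Consider an active box of degree $d$ for a grafted current $\cC$.
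\begin{enumerate}
\item The roots of $Q$ over $D_2$, and those of $Q+\nu/z$ over $1\le|z|<2$, lie in $D_{5/4}$.
\item For some $r\in(1,2)$, we can close up $\cC$ in the box by replacing its part over $|z|\le r$ with the divisor of $Q$ and a chain in $\{|z|=r\}$. The mass of this chain is bounded, and it tends to $0$ with $\nu$, uniformly in $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a monic polynomial of degree $d$ has its roots in $D_r$, then its modulus exceeds $8^{-d}$ outside $D_{r+1/8}$. So changing its constant term by less than $8^{-d}$ keeps the roots in $D_{r+1/8}$. Since $\cC$ misses $G$, the roots of $Q+\nu/z$ lie in $D_1$ for $|z|$ near $2$. Thus the roots of $Q$ lie in $D_{9/8}$ there, and over all of $D_2$ by the maximum principle. A second application gives (1).

By (1), the polynomials $Q$ form a normal family, so the divisors of $Q$ and $Q+\nu/z$ have locally bounded mass over $1<|z|<2$. If $\nu_n\to0$ and $Q_n\to Q$, the two divisors have the same limit there, so their difference tends to $0$ in the local flat topology. Slicing at a suitable radius gives (2).
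\end{proof}

\begin{lemma}
\label{lemma:closed}
Let grafted currents $\cC_n$ converge to $\cC$ in $\wh X\setminus\bigcup K_i$, for fixed or smoothly convergent data $(J',\text{boxes},\eps_i)$. Then $\cC$ satisfies the two conditions in Definition \ref{defn:grafted}.
\end{lemma}

\begin{proof}
Fix a box. By continuity, $\nu(\cC_n)\to\nu(\cC)$. If the box is inactive for infinitely many $n$, then $\nu(\cC)=0$. The holomorphic extensions have bounded area by Stokes' theorem, so they subconverge to an extension of $\cC$. Otherwise, we may assume $Q_n\to Q$, and then $\cC\cap U$ is the divisor of $Q+\nu(\cC)/z$. If $\nu(\cC)=0$, the divisor of $Q$ is the required extension.
\end{proof}

\subsection{Grafting spheres}

Let $S$ be the set of active boxes of $\cC$. Form a manifold $\wh X_S$ from $\wh X\setminus\bigcup_{i\in S}H_i$ by gluing in a copy of $D_2\times\CP^1$ along $U_i=D_2\times D_2$ for each $i\in S$. Removing $H_i$ makes the result Hausdorff, and $J'$ extends over it by the product complex structure. Let $\wt\cC$ be the holomorphic current in $\wh X_S$ obtained by extending $\cC$ over the inactive boxes and taking the closure of the divisor of $zQ_i+\nu_i$ in each $D_2\times\CP^1$. Let $\infty_i$ be the point $z=0$, $w=\infty$, and put $v=1/w$.

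\begin{lemma}
\label{lemma:graft}
For $i\in S$, the part of $\wt\cC$ in the $i^{\text{th}}$ copy of $D_2\times\CP^1$ is irreducible and has multiplicity one. Near $\infty_i$, it is a smooth curve of the form
\begin{equation}
\label{eqn:jet}
z=-\nu_iv^{d_i}+O(v^{d_i+1}).
\end{equation}
Moreover, $I(\wt\cC)=I(\cC)+\sum_{i\in S}(2d_i+2)$.
\end{lemma}

\begin{proof}
Drop the subscript $i$. Near $w=\infty$, the equation is $z(1+a_1v+\cdots+a_dv^d)+\nu v^d=0$. This gives \eqref{eqn:jet} and shows that the divisor meets $D_2\times\{\infty\}$ once, transversely. The divisor contains no fiber, so each of its components surjects onto $D_2$. Its only point over $z=0$ is the smooth point $\infty_i$. Hence it has one component, of multiplicity one.

Let $F_i$ be the class of the fiber $\CP^1$. The intersection number with $D_2\times\{\infty\}$ shows that $[\wt\cC]=[\cC]+\sum F_i$. Since $c_1(F_i)=2$, $F_i\cdot F_j=0$, and $F_i\cdot\cC=d_i$, the index formula follows from \eqref{eqn:indices}.
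\end{proof}

Conversely, consider a nearby curve of the form \eqref{eqn:jet} at $\infty_i$. In $D_2\times\CP^1$, it is defined by a polynomial in $w$ with leading coefficient $z$ whose restriction to $z=0$ is the constant $\nu_i$. So it is again the divisor of some $zQ+\nu_i$.

The condition \eqref{eqn:jet} has real codimension $2d_i+2$. Writing $\wt\cC_\red$ for the simple curve underlying $\wt\cC$, we therefore set
\begin{equation*}
\ind(\cC)=\ind(\wt\cC_\red)-\sum_{i\in S}(2d_i+2).
\end{equation*}
We call $\cC$ \textbf{embedded} if $\wt\cC$ is embedded.

\section{Nets and Index Calculations}
\label{sec:index}

In this section, we choose the boxes and prove Theorem \ref{thm:index}. Fix $L$, $A$, and $\{J_b\}_{b\in B}$.

\subsection{Nets}

Let $Z\subset[0,\infty)\times Y_+$ be the union of the half-cylinders over the orbits of action less than $L$, and let $\Omega=\operatorname{int}(X')\setminus Z$. An irreducible $J_b$-holomorphic curve that meets $X$ also meets $\Omega$. Indeed, it cannot lie in the negative end, by the maximum principle. If it lies in the positive end, it is not a trivial cylinder, so it meets $Z$ in isolated points.

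Let $\mathcal T$ be the set of triples $(b,\cC,\cC')$, where $\cC$ is a $J_b$-holomorphic current in class $A$ whose positive orbit set has action less than $L$, and $\cC'\le\cC$ is a subcurrent that meets $X$. By Lemma \ref{lemma:compact}, $\mathcal T$ is compact in the topology of local convergence on $\wh X$.

\begin{defn}
A \textbf{probe} consists of an integer $d\ge1$, a closed interval $B'\subset B$, a smooth function $\eta\colon B\to[0,1]$ supported in the relative interior of $B'$, and a smooth family $\{\iota_b\}_{b\in B'}$ of embeddings of a neighborhood of $\{0\}\times\ol D_4\subset\C^2$ into $\Omega$. We require $d\iota_b$ to be complex-linear, with respect to $J_b$, at the points with $z=0$. The \textbf{disc} of the probe is $\Delta_b=\iota_b(\{0\}\times\ol D_4)$.

The probe \textbf{detects} $(b,\cC,\cC')$ if $\eta(b)>0$, the current $\cC$ misses the annulus $\{|w|\ge\frac12\}$ in $\Delta_b$, and $\cC\cdot\Delta_b=d$ and $\cC'\cdot\Delta_b>0$.

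A \textbf{net} is a finite set of probes such that the discs present at any given $b$ are pairwise disjoint and every element of $\mathcal T$ is detected by some probe.
\end{defn}

Detection is an open condition, jointly in the triple and the probe.

\begin{prop}
\label{prop:net}
Nets exist. If $B=[0,1]$ and $J_b$ is constant near $\bdry B$, then any nets for $J_0$ and $J_1$ extend to a net over $B$.
\end{prop}

\begin{proof}
In the relative case, keep the given probes for $b$ near $\bdry B$, and cut off their functions $\eta$ within the intervals where $J_b$ is constant. It remains to detect the triples with $b$ in a compact subinterval of $(0,1)$.

Given a triple, choose a point $x\in\Omega$ of $\cC'$ that is a smooth point of the support of $\cC$ and is not on a given disc. Such a point exists because a curve without boundary cannot be contained in a disjoint union of compact discs. For parameters near $b$, choose a smooth family of small embeddings $W_b\colon\ol D_1\times\ol D_1\to\Omega$, missing the given discs, whose \emph{leaves} $\{z\}\times\ol D_1$ are $J_b$-holomorphic. We arrange that the central leaf meets $\cC$ only at its center $x$. After shrinking the first factor, there is a compact neighborhood $\mathcal N$ of the triple on which $\cC$ misses the boundaries of the leaves and $\cC'$ meets the leaves. By positivity of intersections, $\cC'\cap W_b$ then has a connected component that meets every leaf.

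Cover the remaining triples by finitely many such sets $\mathcal N_1,\ldots,\mathcal N_l$. There is an $r>0$ such that all the connected sets just mentioned have diameter greater than $r$. We construct probes for $\mathcal N_1,\ldots,\mathcal N_l$ in turn, all with discs of diameter less than $r$.

Consider a triple in $\mathcal N_j$. The discs constructed at earlier stages and present at $b$ are disjoint closed sets of diameter less than $r$, so they do not cover a connected set of larger diameter. Hence $\cC'$ has a point $y$ in the interior of $W_b$ that lies on none of them. The leaf through $y$ meets $\cC$ in finitely many points. A sufficiently small subdisc of this leaf centered at $y$, used over a short interval of parameters, misses the earlier discs. Trivializing its complex normal bundle gives a probe that detects the triple.

By compactness, finitely many such probes detect all of $\mathcal N_j$. They still do so after we move them slightly into distinct leaves, and then their discs are disjoint.
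\end{proof}

\subsection{Perturbations}

Fix a net, and an open set $\Omega_0$ that contains its discs and has compact closure in $\Omega$.

\begin{defn}
A \textbf{perturbation} $\bp$ consists of the following data, depending smoothly on $b$:
\begin{enumerate}
\item a number $h>0$ such that the maps $(z,w)\mapsto\iota_{i,b}(hz,w)$ embed $\ol D_3\times\ol D_3$ disjointly in $\Omega_0$;
\item an almost complex structure $J_b'$, equal to $J_b$ outside $\Omega_0$, for which these embeddings are holomorphic;
\item non-zero complex numbers $e_i$ with $|e_i|<8^{-d_i}$.
\end{enumerate}
We use these embeddings as boxes of degrees $d_i$ and set $\eps_i=\eta_ie_i$. The \textbf{size} of $\bp$ is the supremum of $h$, $|e_i|$, and $\|J_b'-J_b\|_{C^0}$.
\end{defn}

Perturbations of arbitrarily small size exist. Indeed, the push-forward of the standard complex structure by $\iota_{i,b}$ agrees with $J_b$ along the disc, so it differs from $J_b$ by $O(h)$ where $|z|\le4h$. The structures near $J_b$ are parametrized by a convex set of $J_b$-antilinear endomorphisms, and we cut off the difference in this chart. Linear interpolation in the same chart shows that perturbations over $\bdry B$ of size at most $c$ extend over $B$ with size $O(c)$. In particular, two perturbations of a single $J$ for the same net, of size at most $c$, are joined by a path of size $O(c)$.

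\begin{lemma}
\label{lemma:small}
If the size of $\bp$ is sufficiently small, then every grafted current $\cC$ from $\ba$ to $\bb$ in class $A$ with $\cA(\ba)<L$ has the following properties.
\begin{enumerate}
\item For some $b$, there is a broken $J_b$-holomorphic current with the same orbit sets and relative homology class as $\cC$. In particular, $\cA(\bb)\le\cA(\ba)+\rho(A)$.
\item Every component $C$ of $\wt\cC$ that contains none of the points $\infty_i$ is disjoint from $X$ and has $I(C)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\cC_n$ are counterexamples for perturbations whose sizes tend to $0$. Close them up using Lemma \ref{lemma:roots}(2). The boxes are uniformly Lipschitz, so the masses of the added chains tend to $0$, and Lemma \ref{lemma:compact} applies. This proves (1). Let $(b,\cC)$ be the level of the limit in $\wh X$.

Let $C_n$ be a component violating (2). By Lemma \ref{lemma:graft}, it misses $U_i$ for every active box, so it is a $J'_n$-holomorphic curve in $\wh X$. A subsequence converges locally to some $\cC'\le\cC$.

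Suppose that $C_n$ meets $X$. Then so does $\cC'$, and some probe $i$ detects $(b,\cC,\cC')$. For large $n$, the curve $C_n$ misses the annulus of this probe and has positive intersection number with its disc. Thus $C_n$ meets $U_i$, and box $i$ is inactive. The other boxes stay away from this disc, so $\cC_n$ is holomorphic in a fixed neighborhood of it. Consequently, $\cC_n$ misses a fixed neighborhood of the annulus and has intersection number $d_i$ with the disc. Since $h\to0$, that neighborhood eventually contains the support of $\phi$ in box $i$. Therefore $\psi_i(\cC_n)=1$ and $\nu_i=\eta_ie_i\ne0$, so box $i$ is active. This is a contradiction.

Hence $C_n$ is disjoint from $X$. It lies in the positive end and has at least one positive end and no negative ends. All levels of its broken limit can be viewed as $J_+$-holomorphic currents in $\R\times Y_+$, and they are not all trivial. By Fact \ref{fact:ech}(3), $I(C_n)\ge1$ for large $n$, which is again a contradiction.
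\end{proof}

We call $\bp$ \textbf{small} if its size is so small that Lemma \ref{lemma:small} holds for $\bp$ and along the paths described above from $\bp$ to all perturbations of smaller size. For a fixed small $\bp$, equation \eqref{eqn:energy} and Lemma \ref{lemma:roots}(2) bound the areas of the grafted currents under consideration. By Lemma \ref{lemma:closed}, any sequence of them subconverges to a broken current whose level in $\wh X$ is a grafted current in class $A$.

\subsection{Transversality}
\label{subsec:transversality}

Let $(b,\cC)$ be a grafted current as in Lemma \ref{lemma:small}, with active set $S$. Then $(b,\wt\cC_\red)$ belongs to the moduli space of simple curves in $\wh X_S$ that satisfy \eqref{eqn:jet} with $\nu_i=\eps_i(b)\psi_i$ for $i\in S$. Here $\psi_i$ is evaluated using the multiplicities of $\cC$, and the parts of the curve in the copies of $\ol D_1\times\CP^1$ are ignored. By Lemma \ref{lemma:roots}(1), the support of $\phi$ is away from the boundary of the remaining part, so $\psi_i$ is a smooth function of the curve.

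We call $\bp$ \textbf{generic} if this moduli space is cut out transversely at every such $(b,\wt\cC_\red)$. Its dimension there is $\ind(\cC)+k$, so
\begin{equation}
\label{eqn:ind-lower}
\ind(\cC)\ge-k.
\end{equation}

\begin{lemma}
\label{lemma:generic}
A small perturbation becomes generic if we choose first $J'$ and then the $e_i$ from suitable residual sets. If it is already generic over $\bdry B$, this can be done relative to $\bdry B$.
\end{lemma}

\begin{proof}
We may vary $J'$ freely in the open set obtained by removing the boxes from $\Omega_0$. By the maximum principle for $z$ and $w$, any component that enters a box also meets this open set. A component that misses $\Omega_0$ carries no constraint and is disjoint from $X$ by Lemma \ref{lemma:small}. It is therefore $J_+$-holomorphic, and hence regular.

First impose only that the curve have contact of order $d_i$ with the fiber at $\infty_i$. For residual $J'$, the usual transversality theorem for simple curves with tangency constraints \cite[Section 6]{CM} makes all the resulting moduli spaces smooth near the curves in question. There are countably many of them, even after choosing multiplicities. Let $\nu_i$ denote the coefficient in \eqref{eqn:jet}. On the open subset where $\eta_i\psi_i\ne0$ for $i\in S$, the remaining equations are $\nu_i/(\eta_i\psi_i)=e_i(b)$. By Sard's theorem, they are transverse for residual $e_i$.
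\end{proof}

\subsection{Proof of the inequality}

The multiple components that remain lie in the positive end. We handle them by translation, as Hutchings does in symplectizations \cite{H1}.

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $C_j$ be the components of $\wt\cC$ with multiplicities $m_j\ge2$. By Lemmas \ref{lemma:graft} and \ref{lemma:small}, each $C_j$ lies in $(0,\infty)\times Y_+$ and has $I(C_j)\ge1$.

Replace $m_j-1$ copies of each $C_j$ by upward translates, through successively much larger distances. This does not change the relative homology class. Each translate meets the preceding curves only far out on the positive end, where those curves are close to $Z$. Since $J'=J_+$ near $Z$, the translate is $J_+$-holomorphic near these intersections and on its ends. Elsewhere it is holomorphic for a translate of $J'$. So the union is holomorphic for a single almost complex structure defined near it. Fact \ref{fact:ech}(2) gives $I(\wt\cC)\ge I(\wt\cC_\red)+\sum(m_j-1)I(C_j)$. By Lemma \ref{lemma:graft},
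\begin{equation}
\label{eqn:main-ineq}
I(\cC)\ge\ind(\cC)+\big(I(\wt\cC_\red)-\ind(\wt\cC_\red)\big)+\sum_j(m_j-1)I(C_j).
\end{equation}
Fact \ref{fact:ech}(1) and \eqref{eqn:ind-lower} now give $I(\cC)\ge-k$. If equality holds, there are no $C_j$ and $I(\wt\cC)=\ind(\wt\cC)$.

Suppose that $I(\cC)=1-k$ and that $\ba,\bb$ are generators. All ends of $C_j$ are elliptic, since $m_j\ge2$, so $I(C_j)\ge2$. By \eqref{eqn:main-ineq}, there are no $C_j$. The difference $I(\wt\cC)-\ind(\wt\cC)$ is even and at most $1$, so it vanishes. In both cases the remaining assertions follow from Fact \ref{fact:ech}(1) and genericity.
\end{proof}

\section{Gluing}
\label{sec:gluing}

In this section, we prove Theorem \ref{thm:gluing}. We cut curves along circles and match boundary values, following the method of Kronheimer-Mrowka \cite[Sections 18 and 19]{KM}.

\subsection{Necks}

Consider an equation
\begin{equation}
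\label{eqn:neck}
\bdry_\sigma u=\Lambda u+q(t,u,\bdry_tu)
\end{equation}
for a vector-valued function on a cylinder. Here $\Lambda$ is an invertible self-adjoint first-order elliptic operator on the circle, with spectral projections $\Pi_\pm$, and $q$ is smooth and vanishes to second order at $(u,\bdry_tu)=0$.

\begin{lemma}[{cf.\ \cite[Section 18.3]{KM}}]
\label{lemma:neck}
For all $T\ge1$ and all small $x\in H^{5/2}(S^1)$, there is a unique small solution $u\in H^3([0,T]\times S^1)$ of \eqref{eqn:neck} with $\Pi_-u(0)=\Pi_-x$ and $\Pi_+u(T)=\Pi_+x$. The meaning of ``small'' is independent of $T$. The same holds for $T=\infty$, where the domain is a pair of opposite half-cylinders. The boundary values of $u$ are smooth in $x$ and continuous in $T$. As $T\to\infty$, they converge in $C^1$, as functions of $x$, to those for $T=\infty$.
\end{lemma}

\begin{proof}
Expanding in eigenfunctions shows that the linear boundary value problem has an inverse bounded independently of $T$. The term $q$ defines a smooth map $H^3\to H^2$ with uniform bounds. The implicit function theorem gives the solutions, with uniform $C^2$ bounds in $x$. The two solutions for $T=\infty$ decay exponentially, so their superposition solves the problem of length $T$ up to an exponentially small error. This gives $C^0$ convergence, and the $C^2$ bounds improve it to $C^1$.
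\end{proof}

We use the lemma in two cases. At a hyperbolic orbit, the equation for a holomorphic graph over an unbranched cover of the trivial cylinder has the form \eqref{eqn:neck}, with $\sigma=s$. At a flat elliptic orbit $\gamma$, a current of degree $m$ over a piece of $\R\times\gamma$ is the zero set of a polynomial $w^m+a_1w^{m-1}+\cdots+a_m$ with
\begin{equation}
\label{eqn:poly-neck}
(\bdry_\sigma+i\bdry_t+j\theta)a_j=0,\qquad j=1,\ldots,m.
\end{equation}
This description allows arbitrary branching and multiplicities. Since $\gamma^j$ is non-degenerate, $j\theta\notin\Z$. Thus \eqref{eqn:poly-neck} is a complex-linear instance of \eqref{eqn:neck}.

\subsection{Local models}

Let $\cC$ be an embedded grafted current, or a current with $I=1$ in a symplectization. Cut its ends at a large value of $|\sigma|$. In each box that $\cC$ fits, whether active or not, cut it along a circle $|z|=r$ with $1<r<\frac32$ over which its $d$ sheets are distinct. The other boxes are inactive for all nearby currents. Let $\Sigma$ be the compact surface that remains after discarding the ends, the inner parts of these boxes, and any trivial cylinders over elliptic orbits in the symplectization case. Choose a tubular neighborhood of $\Sigma$ whose fibers near $\bdry\Sigma$ are the coordinate discs.

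We assemble nearby currents from a parameter $b$ and the following pieces:
\begin{enumerate}
\item[(a)] the graph of a small $H^3$ section $\xi$ of the normal bundle of $\Sigma$;
\item[(b)] for each discarded trivial cylinder, of multiplicity $m'$, an $H^3$ solution of \eqref{eqn:poly-neck} of degree $m'$ on the truncated cylinder;
\item[(c)] for each box that was cut, a monic polynomial $Q$ of degree $d$ with holomorphic $H^3$ coefficients on $D_r$, whose boundary value is declared to be $Q+\nu/z$, where $\nu=\eps(b)\psi$ is computed from $\xi$;
\item[(d)] for each hyperbolic end, a decaying solution of \eqref{eqn:neck};
\item[(e)] for each elliptic orbit of multiplicity $m$ in $\ba$ or $\bb$, a single decaying solution of \eqref{eqn:poly-neck} of degree $m$.
\end{enumerate}
Let $\mathcal F$ be the map that records the Cauchy-Riemann equation for $\xi$ and the differences, in $H^{5/2}$, of the boundary values across the cuts. At boxes and elliptic orbits, we compare boundary values as polynomials, by multiplying the factors coming from (a) and (b). These factors are pairwise coprime, so multiplication is a local biholomorphism. The map $\mathcal F$ is smooth. Its zeros give distinct grafted currents (or currents in the symplectization) with the same orbit sets and class as $\cC$. Note that a box may be active for some of these zeros and inactive for others.

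Define $\mathcal F^{\mathrm{sep}}$ in the same way, except that in (e) we use a separate decaying solution for each end of $\cC$ and for each discarded cylinder. Multiplication identifies the domain of $D\mathcal F^{\mathrm{sep}}$ with a closed subspace of the domain of $D\mathcal F$.

\begin{lemma}
\label{lemma:chart}
Let $\cC$ be as in the second part of Theorem \ref{thm:index}, or a current with $I=1$ in a symplectization, in which case take $k=0$. Then $D\mathcal F=D\mathcal F^{\mathrm{sep}}$, and this operator is surjective with kernel of dimension $I(\cC)+k$.
\end{lemma}

\begin{proof}
In an inactive box, the non-negative function $\eta\psi$ vanishes, so $d\nu=0$. By Weierstrass division, variations of $Q$ there correspond to holomorphic normal fields along $\{Q=0\}$. In an active box, variations of $Q$ correspond in the same way to holomorphic normal fields along $\wt\cC$ that vanish to order $d+1$ at $\infty_i$. So, apart from the discarded cylinders, $D\mathcal F^{\mathrm{sep}}$ is the usual linearized problem (that of Section \ref{subsec:transversality} in the grafted case) cut into pieces, and it has the same kernel and cokernel. Each discarded cylinder contributes the invertible operator \eqref{eqn:poly-neck} on $\R\times S^1$. Hence $D\mathcal F^{\mathrm{sep}}$ is surjective with kernel of dimension $I(\cC)+k\in\{0,1\}$.

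It follows that $D\mathcal F$ is surjective. If its domain were larger, then $\mathcal F^{-1}(0)$ would be a manifold of dimension greater than $I(\cC)+k$. But this manifold injects continuously into the set of currents with the same orbit sets and class as $\cC$. By Theorem \ref{thm:index} or Fact \ref{fact:ech}(3), that set is a countable union of manifolds of dimension $I(\cC)+k$. This contradicts the Baire category theorem.
\end{proof}

\begin{lemma}
\label{lemma:surjective}
Let embedded grafted currents $\cC_n$ with $\ind=I$ converge to a possibly broken current whose levels are as in Lemma \ref{lemma:chart}. If the ends of the levels are cut far enough out, then for large $n$ the current $\cC_n$ is assembled from pieces as above, with finite necks from Lemma \ref{lemma:neck} between the levels. The data of the pieces converge to those of the limit.
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, the current $\cC_n$ meets each leaf of a transverse foliation by holomorphic discs exactly once. So it is a graph, and it converges smoothly. In the boxes that were cut and near elliptic orbits, it is given by polynomials with convergent boundary values.

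It remains to treat hyperbolic orbits. Remove from $\cC_n$ the parts near the truncated levels, not counting the trivial cylinders in symplectization levels. What remains is a union of surfaces as in Fact \ref{fact:ech}(4). The index $\ind$ is additive under this decomposition. It is unaffected when a box becomes active, because attaching the sphere changes $\chi$ by $2-2d$ and $c_\tau$ by $2$. The indices of the levels already add up to $I(\cC_n)=\ind(\cC_n)$, so every remaining surface has index $0$. At a hyperbolic orbit, it is therefore a cylinder. These cylinders have small energy, so by \cite{HWZ} they are graphs over unbranched covers that decay exponentially away from their boundaries. Thus they are among the solutions in Lemma \ref{lemma:neck}.
\end{proof}

The hypothesis $\ind=I$ was used only at hyperbolic orbits.

\subsection{Orientations}
\label{subsec:orient}

The coherent orientations of \cite{BM} and \cite[Section 9.5]{HT2} are determined by an oriented capping operator at each orbit. One caps the ordered and marked ends of a curve, and orients the resulting operator on a closed surface by deforming it to a complex-linear operator. At elliptic orbits, the caps are complex-linear and have their complex orientations. These orientations are compatible with linear gluing. They are reversed by exchanging two ends at positive hyperbolic orbits, and by changing the marker of a double end at a negative hyperbolic orbit \cite[Section 1.1]{HT1}.

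We orient $D\mathcal F$, for fixed $b$, by the same rule. Restore the hyperbolic ends and cap them. Then scale to zero the finite rank terms involving $d\psi$ and the antilinear part of the Cauchy-Riemann operator. This is a homotopy through compact perturbations, and it ends at a complex-linear operator, whose determinant has a canonical orientation. In a family, we also use the orientation of $B$.

The Cauchy-Riemann operator does not change during this homotopy in the boxes or along the elliptic ends, where the almost complex structure is integrable. Moving a cut there, or describing an embedded piece by polynomials in place of normal fields, identifies kernels and cokernels throughout the homotopy, and does so complex-linearly at its end. Hence the orientation is independent of the cuts. It varies continuously in each chart, including where a box becomes active. In a symplectization, it is the usual orientation by Lemma \ref{lemma:chart}.

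\subsection{Proof of the gluing theorem}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
By Lemmas \ref{lemma:chart} and \ref{lemma:surjective}, the zero sets of the maps $\mathcal F$ are charts. So $\cM^{-k}$ is discrete for arbitrary orbit sets, and $\cM^{1-k}(\ba,\bb)$ is a $1$-manifold. They are oriented by Section \ref{subsec:orient}. In a broken limit, the grafted level has $I\ge-k$ and every other level has $I\ge1$. Hence $\cM^{-k}$ is finite, and a divergent sequence in $\cM^{1-k}(\ba,\bb)$ subconverges to one of finitely many two-level currents as in the statement.

Fix one of them. The outer orbit set of its symplectization level is a generator, so the trivial cylinders over hyperbolic orbits in that level have multiplicity one. A \textbf{matching} consists of an isomorphism, for each hyperbolic orbit in $\bg$, between the covering of that orbit given by the negative ends of the upper level and the covering given by the positive ends of the lower level. No choice is made at elliptic orbits.

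Given a matching and a large $T$, define a map $\mathcal F_T$ by combining the maps $\mathcal F$ of the two levels and replacing the half-cylinders at $\bg$ by necks of length $T$. There is one neck for each matched pair of hyperbolic ends, and one neck \eqref{eqn:poly-neck} for each elliptic orbit. Remove the translation symmetry of the symplectization level by one linear condition on its section $\xi$. Then $D\mathcal F_\infty$ is invertible by Lemma \ref{lemma:chart}, and $\mathcal F_T\to\mathcal F_\infty$ in $C^1$ by Lemma \ref{lemma:neck}. So for large $T$ the map $\mathcal F_T$ has a unique zero near the given one, depending continuously on $T$. These zeros form a ray in $\cM^{1-k}(\ba,\bb)$. By Lemma \ref{lemma:surjective}, every element close to the broken current lies on one of these rays, and it determines $T$ and the matching. Thus the ends correspond bijectively to matchings.

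To find the sign of an end, drop the linear condition and fix $T$. The kernel of $D\mathcal F_T$ is then close to the translation field of the symplectization level. In this linear problem, let the lengths of the elliptic necks alone tend to infinity. The operators stay surjective and only complex-linear boundary conditions change, so the orientation is preserved. The limit is the ordinary linear gluing of the two levels along their hyperbolic ends. By coherence, the sign is therefore the usual one in Floer theory, with the ends ordered and marked according to the matching. Upward translation points toward the end of the ray if the symplectization level is on top, and away from it otherwise. This gives opposite signs in the two cases when $k=0$. When $k=1$, both levels have odd index, and exchanging them makes the two signs equal. We normalize the signs of $\cM^{-1}$ so that this common sign is negative.

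If $\bg$ is a generator, there is exactly one matching. Otherwise, by the partition conditions, the grafted level has either two simple ends at the same positive hyperbolic orbit of $\bg$ or a double end at a negative hyperbolic orbit of $\bg$. Exchanging the two ends, or the two sheets of the double end, is a free involution of the set of matchings that reverses signs.
\end{proof}

\begin{rmk}
\label{rmk:neck}
The same proof applies to two grafted currents with $I=0$ in cobordisms joined by a long neck, provided that their outer orbit sets are generators and the perturbation on the joined cobordism is generic. Now $T$ is fixed by the length of the neck, and there is no translation symmetry. Each matching gives exactly one current, whose sign is the product of the two signs.
\end{rmk}

\section{The Cobordism Map}
\label{sec:map}

In this section, we prove Theorem \ref{thm:main}. We treat flat ends first and remove that assumption in Section \ref{subsec:nonflat}.

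\subsection{The chain map}

Take $B$ to be a point. By Theorem \ref{thm:gluing} and Lemma \ref{lemma:small}(1), the sum in Definition \ref{defn:map} is finite and lies in $ECC^{L+\rho(A)}$. The signed number of ends of $\cM^1(\ba,\bb)$ is zero. By Theorem \ref{thm:gluing}, it equals
\begin{equation*}
\langle(\Phi_{X,A}\bdry-\bdry\Phi_{X,A})\ba,\bb\rangle.
\end{equation*}
So $\Phi_{X,A}$ is a chain map. The first assertion of Theorem \ref{thm:main}(4) is Lemma \ref{lemma:small}(1).

\subsection{Invariance}

For a generic perturbation over $B=[0,1]$ satisfying Lemma \ref{lemma:small}, let $\Psi$ be the map that counts $\cM^{-1}$. It takes values in $ECC^{L+\rho(A)}$ by Lemma \ref{lemma:small}(1). Counting the boundary points and ends of $\cM^0(\ba,\bb)$ shows that the maps at $b=0$ and $b=1$ satisfy
\begin{equation}
\label{eqn:homotopy}
\Phi_1-\Phi_0=\bdry\Psi+\Psi\bdry.
\end{equation}
Applied to a constant family of structures and nets, this shows that all small generic perturbations for a given $J$, net, and $\Omega_0$ yield chain homotopic maps.

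Now take two such choices. Join the admissible structures by a path, extend the nets by Proposition \ref{prop:net}, and enlarge $\Omega_0$ so that it contains both given sets and all discs. By the previous paragraph, we may take the two perturbations as small as we like. They then extend to a small generic perturbation over $B$, and \eqref{eqn:homotopy} applies. Nothing changes if $\omega$ depends on $b$, except that $\rho(A)$ is replaced by $\max_b\rho_b(A)$. Finally, choices made for $L$ are also valid for any smaller $L$. This proves Theorem \ref{thm:main}(1).

\subsection{Composition}

Choose admissible structures on $\wh X_1$ and $\wh X_2$ that agree on the ends over $Y$. Choose nets for $(X_1,A_1,L)$ and $(X_2,A_2,L+\rho(A_1))$. Let $X(R)$ be obtained by inserting a neck $[0,R]\times Y$; as usual, we regard it as $(X,\omega)$ with an admissible structure depending on $R$. On $X(R)$, use the union of the two nets and the union of the two sets $\Omega_0$. A perturbation on $X(R)$ is then a pair $(\bp_1,\bp_2)$ of perturbations with the same $h$. Let $A$ range over all classes that restrict to $A_1$ and $A_2$. These all have $\rho(A)=\rho(A_1)+\rho(A_2)$.

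We claim that for large $R$ the union of the nets is a net, and that the size required in Lemma \ref{lemma:small} is independent of $R$ and $A$. For bounded $R$, uniformity follows from the proof of that lemma. Consider a sequence with $R\to\infty$, of holomorphic currents or of grafted currents for perturbations whose sizes tend to $0$. Its limit has levels in $\wh X_1$ and $\wh X_2$ in the classes $A_1$ and $A_2$, with positive orbit sets of action less than $L$ and $L+\rho(A_1)$, respectively. The neck contains no closed curves, so a component that meets $X(R)$ meets $X_1$ or $X_2$. Its limit in that level is detected by a probe. For holomorphic currents, this probe detects the terms of the sequence for large $R$, which proves the first claim. For grafted currents, the proof of Lemma \ref{lemma:small} now applies and proves the second.

Choose a small pair $(\bp_1,\bp_2)$ that is generic on $X_1$, on $X_2$, and on $X(R)$ for all large integers $R$. This is possible by Lemma \ref{lemma:generic}, because there are countably many conditions. By the claim, this pair computes $\Phi_{X,A}$ for each such $R$. For fixed $R$, compactness shows that only finitely many $A$ contribute.

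Keep the pair fixed and let $R\to\infty$. Grafted currents with $I=0$ between generators subconverge to broken currents whose two grafted levels have $I\ge0$. So both have $I=0$, and there are no other levels. By Remark \ref{rmk:neck}, $\sum_A\Phi_{X,A}=\Phi_{X_2,A_2}\circ\Phi_{X_1,A_1}$ on the chain level for large $R$. This proves Theorem \ref{thm:main}(2).

\subsection{Local weights and closed manifolds}

Let $\cK$ be a compact set of unbroken $J$-holomorphic currents with $I=0$ between two generators. We call $\cK$ \textbf{isolated} if it is open in the space of broken $J$-holomorphic currents. Its \textbf{weight} $n(\cK)$ is the signed number of grafted currents near $\cK$ for a generic perturbation of sufficiently small size.

By Lemma \ref{lemma:compact}, the grafted currents in an isolating neighborhood of $\cK$ stay away from its boundary when the size is small. So all the preceding arguments apply inside this neighborhood, where there is no breaking. There it suffices for the probes to detect the multiple components of the currents in $\cK$, provided that $\Omega_0$ meets all their components that meet $X$. Indeed, a limit of multiple components is multiple, and the other components need only transversality. One-parameter families give compact oriented cobordisms. Hence $n(\cK)$ is independent of the choices, and it is constant in any family $(J_b,\cK_b)$ whose union is compact and isolated. By choosing probes separately, we also see that weights multiply for currents with disjoint supports and disjoint sets of asymptotic orbits.

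If the currents in $\cK$ are embedded, we need no probes, and we can take $J'$ to be $C^\infty$-close to $J$. If they are also regular of index $0$, they persist to $J'$ with the same signs. By Lemmas \ref{lemma:chart} and \ref{lemma:surjective}, there are no other $J'$-holomorphic currents near $\cK$. So $n(\cK)$ is their signed count, which completes the proof of Theorem \ref{thm:main}(4).

\begin{lemma}
\label{lemma:linear}
Let $C$ be an embedded torus, or an embedded cylinder from an embedded elliptic orbit in $Y_+$ to one in $Y_-$. Suppose that a neighborhood of $C$ is biholomorphic to a neighborhood of the zero section in a holomorphic line bundle $N$, compatibly with the flat coordinates on the ends. Suppose that $\ol\bdry$ is invertible on $N^j$ for $j=1,\ldots,m$, with the norms given by $w$ on the ends. Then $mC$ is isolated and $n(mC)=1$.
\end{lemma}

\begin{proof}
A nearby current is the divisor of $w^m+a_1w^{m-1}+\cdots+a_m$, where $a_j$ is a holomorphic section of $N^j$ that decays on the ends. Thus $mC$ is isolated.

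Use one box of degree $m$, given by a coordinate on $C$ and a linear fiber coordinate, and take $J'=J$. Nearby grafted currents have $\psi=1$. They are described as above, except that $a_m$ has a simple pole with residue $\eps$. By invertibility, there is exactly one of them, and it has $a_1=\cdots=a_{m-1}=0$. Counting degrees or winding numbers shows that $a_m$ has one simple zero on a torus and no zeros on a cylinder. So this grafted current is embedded. Its operator $D\mathcal F$ is equivalent to $\ol\bdry$ on $N\oplus\cdots\oplus N^m$, and hence is complex-linear and invertible. The current therefore persists uniquely, with sign $+1$, when we make the perturbation generic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(5)]
We follow the deformation strategy of \cite{T2,U}, using these results of Taubes \cite[Section 5]{T1}; see also \cite{M}.

For generic compatible $J$ and $A$ as in the statement, there are finitely many currents in class $A$. Each is a disjoint union of regular embedded curves of index $0$, in which only tori of square zero can have multiplicity greater than $1$. The invariant $Gr(X,A)$ is the sum over these currents of the products of weights $r(C,m)$, where $r(C,1)$ is the sign of $C$. A torus is \emph{$m$-non-degenerate} if its normal operator is invertible on all unbranched covers of degree at most $m$. In that case $mC$ is isolated, $r(C,m)$ is locally constant, and $r(C,m)=1$ if the operator is complex-linear. Along a generic path of pairs $(J,C)$, $m$-non-degeneracy fails at finitely many walls. As $J$ crosses a wall, either two tori $C'$ and $C''$ are created or annihilated together, or $C$ persists and a torus in class $2[C]$ bifurcates from a double cover of $C$. The $r$-weighted count of currents near $mC$ is the same on both sides.

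It suffices to show that $n(mC)-r(C,m)$ vanishes for tori. It does so for $m=1$. Assume that it does so for all multiplicities less than $m$. The $n$-weighted count near $mC$ is also the same on both sides of a wall. By induction and multiplicativity, the two weights agree on every current near $mC$ other than the $m$-fold multiples of a single torus. So the difference is unchanged at a wall of the second kind, and it takes opposite values on $C'$ and $C''$ at a wall of the first kind. Its absolute value is therefore constant along a generic path of pairs.

By the symplectic neighborhood theorem, we can deform $J$, keeping $C$ holomorphic, until a neighborhood of $C$ is a neighborhood of the zero section in a flat unitary line bundle of infinite order. There the difference vanishes by Lemma \ref{lemma:linear}.
\end{proof}

\subsection{Trivial cobordisms and non-flat ends}
\label{subsec:nonflat}

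\begin{lemma}
\label{lemma:thin}
Fix $a>0$ and a non-degenerate generic pair $(\lambda,J)$ on $Y$. Let $(\lambda_1,J_1)$ and $(\lambda_2,J_2)$ be sufficiently close flat approximations. Give $W=[-a,0]\times Y$ the form $d(e^s\lambda_s)$, where $\lambda_s$ interpolates from $\lambda_2$ near $s=-a$ to $\lambda_1$ near $s=0$ by a fixed cutoff function. Then the chain map of $W$ can be taken to send each generator to itself.
\end{lemma}

\begin{proof}
The completion of $([-a,0]\times Y,d(e^s\lambda))$ has an admissible structure $J^0$ that becomes $J$ after reparametrizing $s$. Choose an admissible $J_W$ that is $C^0$-close to $J^0$ and for which $\R\times\gamma$ is holomorphic for every orbit $\gamma$ of action less than $L$. By Lemma \ref{lemma:compact} and Fact \ref{fact:ech}(3), every broken $J_W$-holomorphic current from $\ba$ with $I=0$ lies in a small tubular neighborhood of $\R\times\ba$. There, each component has the same total multiplicity at its positive and negative ends, for homological reasons. So the current ends at $\ba$. It is unbroken, because a symplectization level would have zero energy. The coefficient of $\ba$ is thus a product of weights, one for each orbit $\gamma$ of $\ba$.

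Let $\gamma$ be elliptic, with multiplicity $m$ and rotation number $\theta$. Suppose that a component other than $\R\times\gamma$ has positive ends of multiplicities $p_i$ and negative ends of multiplicities $q_j$. By the asymptotic winding bounds \cite[Section 6]{H1}, its intersection number with $\R\times\gamma$ is at most
\begin{equation*}
\sum_i\lfloor p_i\theta\rfloor-\sum_j\lceil q_j\theta\rceil<0,
\end{equation*}
which is impossible. So the only current is $m(\R\times\gamma)$. Extend the flat coordinates on the two ends to a holomorphic structure on the normal bundle and to a tubular neighborhood map whose derivative is complex-linear along the zero section. After a $C^0$-small change, we may assume that this map is $J_W$-holomorphic near the zero section. The Conley-Zehnder indices at the two ends agree, so the operators in Lemma \ref{lemma:linear} have index $0$, and the winding bounds show that they are injective. Hence the weight is $1$.

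Let $\gamma$ be hyperbolic. Its multiplicity is $1$, so no probes are needed, and the weight is an ordinary signed count of cylinders near $\R\times\gamma$. Deform $J_W$ to $J^0$ through $C^0$-close structures, moving the ends along the paths in Fact \ref{fact:flat}. These are the paths along which the generators and their orientations are identified. The curves stay near $\R\times\gamma$ and cannot break, so the count is constant. For $J^0$, the only curve is $\R\times\gamma$, and its sign is $+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\lambda_\pm,J_\pm)$ be arbitrary non-degenerate generic pairs, and choose close flat approximations $(\lambda_\pm',J_\pm')$. On collars of $\bdry X$, replace $\omega=d(e^s\lambda_\pm)$ by $d(e^s\lambda_s)$, where $\lambda_s$ interpolates to $\lambda'_\pm$ near the boundary. The new form is $C^0$-close to $\omega$, hence symplectic, and it has the same $\rho$. Definition \ref{defn:map} refers to this cobordism, and Fact \ref{fact:flat} identifies its chain complexes with the original ones.

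Suppose that we change the approximation at one end. Up to an exact deformation, the two resulting cobordisms are obtained from a common one by attaching collars as in Lemma \ref{lemma:thin}. By that lemma, and by parts (1) and (2) for flat ends, their maps are chain homotopic. This completes (1).

Part (2) follows by choosing flat approximations on $Y_+$, $Y$, and $Y_-$. Part (3) is Lemma \ref{lemma:thin} with equal approximations. For the first assertion of (4), apply the flat case to a sequence of approximations and admissible structures converging uniformly to $J$, and use Lemma \ref{lemma:compact}. There are finitely many pairs $(\ba,\bb)$, so one term of the sequence works for all of them. The rest of (4) and part (5) were proved above.
\end{proof}

\begin{thebibliography}{HWZ}

\bibitem[Be]{Be} G. Beiner, \emph{Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.

\bibitem[BM]{BM} F. Bourgeois and K. Mohnke, \emph{Coherent orientations in symplectic field theory}, Math. Z. \textbf{248} (2004), 123--146.

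\bibitem[C1]{C1} G. Chen, \emph{An alternative definition of cobordism map of ECH}, arXiv:1703.08916.

\bibitem[C2]{C2} G. Chen, \emph{On cobordism maps on periodic Floer homology}, arXiv:1709.04270.

\bibitem[C3]{C3} G. Chen, \emph{Computing the $U$ maps on ECH of prequantization bundles}, arXiv:2608.16625.

\bibitem[CM]{CM} K. Cieliebak and K. Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov-Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem[DS]{DS} S. Donaldson and I. Smith, \emph{Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology \textbf{42} (2003), 743--785.

\bibitem[G]{G} C. Gerig, \emph{Taming the pseudoholomorphic beasts in $\R\times(S^1\times S^2)$}, Geom. Topol. \textbf{24} (2020), 1791--1839.

\bibitem[HWZ]{HWZ} H. Hofer, K. Wysocki, and E. Zehnder, \emph{Finite energy cylinders of small area}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 1451--1486.

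\bibitem[H1]{H1} M. Hutchings, \emph{An index inequality for embedded pseudoholomorphic curves in symplectizations}, J. Eur. Math. Soc. \textbf{4} (2002), 313--361.

\bibitem[H2]{H2} M. Hutchings, \emph{The embedded contact homology index revisited}, CRM Proc. Lecture Notes \textbf{49} (2009), 263--297.

\bibitem[H3]{H3} M. Hutchings, \emph{Lecture notes on embedded contact homology}, Bolyai Soc. Math. Stud. \textbf{26} (2014), 389--484.

\bibitem[HT1]{HT1} M. Hutchings and C. H. Taubes, \emph{Gluing pseudoholomorphic curves along branched covered cylinders I}, J. Symplectic Geom. \textbf{5} (2007), 43--137.

\bibitem[HT2]{HT2} M. Hutchings and C. H. Taubes, \emph{Gluing pseudoholomorphic curves along branched covered cylinders II}, J. Symplectic Geom. \textbf{7} (2009), 29--133.

\bibitem[HT3]{HT3} M. Hutchings and C. H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions II}, Geom. Topol. \textbf{17} (2013), 2601--2688.

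\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[Le]{Le} M. Lejmi, \emph{Strictly nearly K\"ahler $6$-manifolds are not compatible with symplectic forms}, C. R. Math. Acad. Sci. Paris \textbf{343} (2006), 759--762.

\bibitem[M]{M} D. McDuff, \emph{Lectures on Gromov invariants for symplectic $4$-manifolds}, arXiv:dg-ga/9606005.

\bibitem[MST]{MST} M. Miranda, P. A. S. Salom\~ao, and J. Trejos, \emph{Obstruction to symplectic embeddings between toric domains}, arXiv:2608.27905.

\bibitem[RT]{RT} T. Rivi\`ere and G. Tian, \emph{The singular set of $1$-$1$ integral currents}, Ann. of Math. \textbf{169} (2009), 741--794.

\bibitem[R]{R} J. Rooney, \emph{Cobordism maps in embedded contact homology}, arXiv:1912.01048.

\bibitem[T1]{T1} C. H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension $4$}, J. Differential Geom. \textbf{44} (1996), 818--893.

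\bibitem[T2]{T2} C. H. Taubes, \emph{Seiberg-Witten and Gromov invariants for symplectic $4$-manifolds}, International Press, 2000.

\bibitem[T3]{T3} C. H. Taubes, \emph{Embedded contact homology and Seiberg-Witten Floer cohomology I}, Geom. Topol. \textbf{14} (2010), 2497--2581.

\bibitem[U]{U} M. Usher, \emph{The Gromov invariant and the Donaldson-Smith standard surface count}, Geom. Topol. \textbf{8} (2004), 565--610.

\end{thebibliography}

\end{document}
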